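# Estimation of Counterfactual Equilibria in Asymmetric Auctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the equilibrium of a counterfactual first-price auction among asymmetric bidders can be estimated nonparametrically at the parametric rate, efficiently, and without choosing an input parameter. The counterfactuals include mergers, entry, exit and, under a regularity condition, bid preferences. The estimator solves the counterfactual game at the empirical distributions of shape-constrained pseudo values. These distributions are discrete and converge at roughly a cube-root rate. The estimated bid quantile functions nevertheless converge at rate $\sqrt T$ in the number of auctions $T$, uniformly over the whole support, to a Gaussian process. They attain the semiparametric efficiency bound, and the ordinary bootstrap is consistent. The same is true for revenue, market shares, bidder surplus and welfare. The main step is a linearization of the equilibrium map at arbitrarily asymmetric value distributions, with a remainder bound that covers discontinuous perturbations.

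## 1 Introduction

We provide a distribution theory for one of the main uses of structural auction models. A researcher recovers the value distributions of asymmetric bidders from their bids, changes the market, and solves for the new equilibrium. We show that a simple version of this procedure is $\sqrt T$-consistent, asymptotically normal and efficient. It needs no bandwidth, trimming or boundary correction, and resampling auctions gives valid inference. To our knowledge, no limit distribution was previously available for a nonparametric estimator of a counterfactual asymmetric equilibrium.

With symmetric bidders, counterfactual bids are explicit linear functionals of the value quantile function. With asymmetric bidders, they solve a nonlinear boundary value problem that is singular at the lowest bid and has a free boundary at the highest. Estimation makes matters worse. The estimated values are discrete, so the estimated game is played in mixed strategies, and its bidders may skip intervals of bids. The largest pseudo values need not even be consistent.

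Two observations resolve these problems. First, the logarithms of the bid distribution functions satisfy a linear system whose matrix defines an indefinite quadratic form. Evaluated at the difference between two equilibria, this form decreases in the bid, up to the difference between the primitives. This gives a preliminary bound that needs no smoothness of the estimated game, and it shows that the linearized problem is well posed. Second, to first order the equilibrium depends on the value distributions only through their integrals. Shape-constrained estimators recover these integrals at rate $\sqrt T$. The cube-root error enters only through its square, which is negligible.

Our first step is the greatest convex minorant estimator of Pinkse and Schurter (2019), which extends that of Luo and Wan (2018) to asymmetric bidders. Pinkse and Schurter obtain $\sqrt T$ limits for features of the observed auction, such as bidder surplus. They confine their counterfactual analysis (their section 6.5) to symmetric bidders, because the asymmetric equilibrium has no closed form. The inference results of Gimenes and Guerre (2022), Zincenko (2024) and Andreyanov and Franguridi (2021) also concern symmetric bidders. For asymmetric bidders, Campo, Perrigne and Vuong (2003) extend the estimator of Guerre, Perrigne and Vuong (2000). Cherapanamjeri, Daskalakis, Ilyas and Zampetakis (2022) bound the error in value distributions estimated from winning bids. Neither paper studies the distribution of a re-solved equilibrium.

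On the theory side, Lebrun (2002) establishes continuity of the equilibrium in the value distributions. Fibich and Gavious (2003) expand it around the symmetric case, and Lebrun (2009) proves differentiability there with respect to parameters. Our expansion holds away from symmetry and for nonparametric, discontinuous perturbations. Fibich and Gavish (2012) study the saddle-point structure at the lowest bid. Indefinite Lyapunov forms are a classical tool for such problems (Coppel, 1978). That integrated isotonic estimators can be accurate to the parametric order goes back to Kiefer and Wolfowitz (1976).

Several issues are outside our scope. We do not allow binding reserve prices, endogenous entry, risk aversion or auction-level heterogeneity, and we assume that all bids are observed. Our results are asymptotic, at a fixed data generating process, and we report no simulations.

Section 2 describes the model. Section 3 contains the estimator and the main theorems, section 4 treats derived objects, and section 5 concludes. All proofs are in appendix A.

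## 2 First-price auction model with independent private values

There are $n\ge2$ risk-neutral bidders, who submit nonnegative bids. By an *equilibrium* we mean a Bayes–Nash equilibrium, possibly in mixed strategies, in which nobody bids above her value. The tie-breaking rule is arbitrary and may depend on values.

**Assumption 1.** Values are independent across bidders and auctions. Bidder $i$'s value distribution $F_i$ has support $[0,1]$ and a Lipschitz density that is bounded away from zero. We observe the equilibrium bids $b_{i\ell}$ of all bidders in auctions $\ell=1,\dots,T$.

The estimator does not use the endpoints of the support. The upper endpoint is a normalization, and remark 1 in the appendix covers a positive lower endpoint. Write $\beta_i$ for bidder $i$'s bid function, $G_i$ and $g_i$ for her bid distribution and density, $P_i=\prod_{j\ne i}G_j$, and $\bar b$ for the highest bid.

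The counterfactual auction has $m\ge2$ bidders with independent values distributed as
$$
F_k^*(v)=\prod_{i=1}^nF_i(v/\sigma_k)^{a_{ki}},\qquad k=1,\dots,m. \tag{1}
$$
The researcher chooses the constants $\sigma_k>0$ and the nonnegative integers $a_{ki}$, with $a_k=\sum_ia_{ki}\ge1$. Thus bidder $k$ has the highest value in a group containing $a_{ki}$ copies of bidder $i$. This covers mergers, efficient cartels, entry and exclusion. The factor $\sigma_k$ represents a bid preference: multiplying a bidder's bid by $\sigma_k$ for ranking purposes is equivalent to multiplying her value by $\sigma_k$.

Equilibria of both auctions exist (Lebrun, 1996, 1999). Their bid distributions are unique (Lebrun, 2006), as lemma 2 below also shows. Let $G_k^*$ be the counterfactual bid distributions, $P_k^*=\prod_{j\neq k}G_j^*$, and let $V_k^*$ and $Q_k^*$ be the value and bid quantile functions. Then $Q_k^*(\tau)$ is the bid of the type with rank $\tau$.

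**Assumption 2.** The $G_k^*$ have a common upper endpoint $\bar b^*$, at which their densities have positive limits.

Assumption 2 holds automatically if the $\sigma_k$ are equal or if $m=2$ (lemma 3). It therefore restricts only bid preferences with three or more bidders.

## 3 Nonsmooth estimation of the counterfactual equilibrium

### 3.1 Estimator

Start from any distribution functions $\tilde G_1,\dots,\tilde G_n$ and put $\tilde P_i=\prod_{j\ne i}\tilde G_j$.

1. Let $\tilde\alpha_i$ be the left derivative of the greatest convex minorant of the expected payment function $p\mapsto p\tilde P_i^{-1}(p)$ on $[0,1]$. Set $\tilde\alpha_i(0)=\tilde\alpha_i(0+)$.
2. Let $\tilde F_i$ be the distribution of the pseudo value $\tilde\alpha_i\{\tilde P_i(B)\}$, where $B\sim\tilde G_i$.
3. Form $\tilde F_k^*$ as in (1). Let $\tilde Q_k^*$ be the bid quantile functions in any equilibrium of the resulting game.

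Our estimator $\hat Q^*$ is the output when $\tilde G_i=G_{iT}$, the empirical distribution of bidder $i$'s bids. The estimated game then has finitely many types. Wang, Shen and Zuo (2020) show that such a game has an equilibrium when ties favor the higher value, and they give an algorithm to compute it.

### 3.2 The derivative

Let $\delta=(\delta_1,\dots,\delta_n)$ be bounded measurable functions on $[0,\bar b]$, representing errors in the bid distributions. We define the first-order effect of $\delta$ in two stages.

The first stage is the effect on $\int_0^vF_k^*$. Put
$$
Z_i=\frac{\delta_i}{G_i},\qquad Y_i=\sum_{j\ne i}Z_j\circ\beta_i,\qquad \gamma_i(v)=\frac{g_i\{\beta_i(v)\}\{v-\beta_i(v)\}^2}{F_i(v)},\qquad \Phi_k=\prod_iF_i^{a_{ki}}.
$$
For $0<v\le1$, define
$$
J_k^\circ(\sigma_kv)=\sigma_k\sum_ia_{ki}\Big[(\Phi_k\gamma_iY_i)(v)+\int_0^v\big\{\Phi_k\,(Z_i\circ\beta_i)-(\Phi_k\gamma_i)'Y_i\big\}\,du\Big]. \tag{2}
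$$

The second stage is the effect on the equilibrium. We use the variable $t=\log b\le\bar t=\log\bar b^*$. Let $A=\mathbf 1\mathbf 1^\top-I$ be $m\times m$, and put
$$
y_k(t)=\log G_k^*(e^t),\qquad h=y',\qquad w=Ah,\qquad x_k(y)=\log V_k^*(e^y),\qquad \xi_k=e^{x_k(y_k)}.
$$
The first-order conditions say that $w_k=b/(\xi_k-b)$. Let $D$ be diagonal with entries $D_k=w_k(1+w_k)x_k'(y_k)$, and let $\mu_k=w_k(1+w_k)/(\xi_ke^{y_k}h_k)$. The first-order effect $\Delta^\circ$ on $y$ solves
$$
(A\Delta^{\circ\prime}+D\Delta^\circ)_k=\mu_k\frac{d}{dt}J_k^\circ(\xi_k),\qquad \Delta^\circ(\bar t)\in\operatorname{span}h(\bar t),\qquad \Delta^\circ(t)=O(e^{-t}). \tag{3}
$$
Since $J^\circ$ need not be differentiable, we interpret (3) as follows. With $N_k^\circ=-\mu_kJ_k^\circ(\xi_k)$, the function $z^\circ=\Delta^\circ+A^{-1}N^\circ$ is locally absolutely continuous and satisfies
$$
z^{\circ\prime}+A^{-1}Dz^\circ=\Lambda N^\circ,\qquad \Lambda=A^{-1}\{\operatorname{diag}(\mu_k'/\mu_k)+DA^{-1}\}. \tag{4}
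$$
Finally, define
$$
L_k\delta(\tau)=-Q_k^*(\tau)\,\Delta_k^\circ(t)/h_k(t),\qquad t=\log Q_k^*(\tau),\quad 0<\tau\le1.
$$
Lemma 4 shows that (3) has exactly one solution and that $L$ is a bounded linear operator for the supremum norms.

**Example 1.** If the counterfactual auction is the observed one, substitution shows that $\Delta^\circ_k(t)=Z_k(e^t)$ solves (3) whenever $\delta(\bar b)=0$. Then $L_k\delta=-(\delta_k/g_k)\circ G_k^{-1}$, the familiar derivative of the quantile map.

### 3.3 Asymptotics

Our first result is deterministic. It applies to any perturbation that is no rougher than an empirical process.

**Theorem 1.** *Let assumptions 1 and 2 hold. There are $C,\varepsilon_0>0$ with the following property. Let $0<\varepsilon\le\varepsilon_0$, and let the $\tilde G_i$ be distributions on $[0,\bar b]$ such that $\delta_i=\tilde G_i-G_i$ satisfies*
$$
|\delta_i(b')-\delta_i(b)|\le\varepsilon|b'-b|^{1/2}+\varepsilon^2\ \text{ for all }b,b'\in\mathbb R,\qquad\text{and}\qquad \tilde\alpha_i(1)\le\varepsilon^{-2/3}. \tag{5}
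$$
*Then, for every equilibrium selected in step 3,*
$$
\max_k\sup_{0<\tau\le1}\big|\tilde Q_k^*(\tau)-Q_k^*(\tau)-L_k\delta(\tau)\big|\le C\varepsilon^{4/3}.
$$

In a sample, (5) holds with $\varepsilon$ of order $\sqrt{\log T/T}$. This leads to the main result. Probabilities are outer probabilities where necessary.

**Theorem 2.** *Let assumptions 1 and 2 hold.*

*(i) Uniformly in $k$ and $\tau\in(0,1]$,*
$$
\hat Q_k^*(\tau)-Q_k^*(\tau)=L_k(G_T-G)(\tau)+O_p\{(\log T/T)^{2/3}\}.
$$
*Hence $\sqrt T(\hat Q^*-Q^*)\rightsquigarrow L(\mathbb B_1\circ G_1,\dots,\mathbb B_n\circ G_n)$ in the supremum norm, where the $\mathbb B_i$ are independent Brownian bridges.*

*(ii) Every finite collection of the $\hat Q_k^*(\tau)$ is regular and attains the semiparametric efficiency bound in the model of assumption 1.*

*(iii) Let $\hat Q^{*\dagger}$ be the estimator computed from $T$ auctions drawn with replacement from the sample. Given the data, $\sqrt T(\hat Q^{*\dagger}-\hat Q^*)$ converges weakly in probability to the limit in (i).*

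Part (iii) means that a researcher never has to solve (3). It suffices to repeat steps 1–3 on resampled auctions. The bootstrap is valid even though it is known to fail for pointwise isotonic estimators (Sen, Banerjee and Woodroofe, 2010), because their pointwise error is of second order here.

## 4 Derived objects

Let $p_k^*=P_k^*\circ Q_k^*$ be bidder $k$'s probability of winning as a function of her rank. Her market share, expected payment and contribution to welfare are
$$
\int_0^1p_k^*\,d\tau,\qquad \frac1{\sigma_k}\int_0^1Q_k^*p_k^*\,d\tau,\qquad \frac1{\sigma_k}\int_0^1V_k^*p_k^*\,d\tau. \tag{6}
$$
Revenue, bidder surplus and total welfare are linear combinations of these. We estimate each by the same integral in the estimated game. When all $\sigma_k=1$, we also consider the expected price in a second-price auction among the counterfactual bidders, estimated by plugging in the estimated value distributions.

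**Theorem 3.** *Let assumptions 1 and 2 hold. Let $\vartheta$ be any finite vector of these objects, possibly from different counterfactuals, and let $\hat\vartheta$ be its estimator. There is a bounded linear map $L^\vartheta$ such that*
$$
\hat\vartheta-\vartheta=L^\vartheta(G_T-G)+O_p\{(\log T/T)^{2/3}\}.
$$
*The estimator is $\sqrt T$-asymptotically normal, regular and efficient, and the bootstrap consistently estimates its limit distribution.*

Theorem 3 gives confidence intervals for the revenue effect of a merger. It also gives them for the revenue difference between first-price and second-price auctions, whose sign theory leaves open when bidders are asymmetric (Maskin and Riley, 2000).

## 5 Conclusion

Counterfactual equilibria of asymmetric first-price auctions can be estimated at the parametric rate, although the value distributions behind them cannot. Unsmoothed pseudo values suffice for efficiency, and the bootstrap suffices for inference. Natural next questions concern data on winning bids only, and bid preferences large enough for assumption 2 to fail.

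## A Proofs

The positive constants $c,C$, and those implicit in $O(\cdot)$ and $\asymp$, depend only on the true distributions and the counterfactual. Throughout, $\varepsilon$ is small and
$$
\rho(v)=\{\varepsilon^2/(v\wedge1)\}^{1/3}.
$$

### A.1 Equilibrium

In this subsection we consider a generic auction with $m\ge2$ bidders and independent, bounded, nonnegative values, and we omit stars. Let $b_0=\inf\{b:G_k(b)>0\text{ for all }k\}$ and $U_k(v)=\sup_s(v-s)P_k(s)$. Facts like those in lemma 1 are known (e.g. Jin and Lu, 2022). We prove the version we need.

**Lemma 1.** *In any equilibrium:*

*(a) $G_k\ge F_k$, each $G_k$ is continuous on $(b_0,\infty)$, and $G_k(b_0)>F_k(b_0)$ for at most one $k$.*

*(b) $1/P_k$ is convex on $(b_0,\infty)$. Hence each $\log G_k$ is locally Lipschitz there.*

*(c) For almost every $b>b_0$, the number $\xi_k=b+P_k(b)/P_k'(b)\in(b,\infty]$ satisfies*
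$$F_k(\xi_k-)\le G_k(b)\le F_k(\xi_k).$$
*If $\xi_k<\infty$, then $b$ maximizes $(\xi_k-s)P_k(s)$ over $s\ge b_0$. Otherwise $P_k(b)=1$.*

**Proof.** (a) The first claim holds because nobody overbids. By bidding just above $s$, a bidder wins with probability at least $P_k(s)$. So almost every value–bid pair satisfies $(v-b)P_k(b)=U_k(v)$.

If $v>b_0$, then $U_k(v)>0$. Such a type almost surely bids at least $b_0$ and wins whenever no rival bids more. Two bidders therefore cannot both put an atom of such types on the same bid. This proves the last claim.

Suppose that $k$ has an atom at $b>b_0$. A rival $j$ who bids just below $b$ has a markup bounded away from zero, and $P_j$ jumps at $b$. She would gain by raising her bid, so no rival bids just below $b$. Then $P_k$ is constant on some $(b-d,b]$, and $k$ gains by bidding less. This contradiction proves continuity.

(b) Let $b>b_0$ be in the support of $G_j$. Taking limits of value–bid pairs, $b$ is optimal for some value $\varphi_j>b$. Hence
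$$
1/P_j(s)\ge(\varphi_j-s)/U_j(\varphi_j)\quad\text{for all }s>b_0,\text{ with equality at }s=b. \tag{7}
$$
If $1/P_k$ is not convex, a quadratic $\chi$ with $\chi''<0$ touches it locally from above at some $b>b_0$. Let $S$ be the set of bidders whose bid support contains $b$. By (7), $k\notin S$. The set $S$ is not empty, since $P_k$ is not constant near $b$. It is not a singleton $\{j\}$, since $P_j$ would then be constant near $b$, contrary to (7).

Put $\nu=|S|-1\ge1$. Near $b$, the product $\prod_{j\in S}P_j$ is a constant times $P_k^\nu$. For $j\in S$, let $e_j(s)\ge0$ be the logarithm of the ratio of the two sides of (7). Near $b$,
$$
0\le\sum_{j\in S}e_j(s)\le E(s):=\nu\log\chi(s)-\sum_{j\in S}\log(\varphi_j-s)+\text{constant},\qquad E(b)=0.
$$
Thus $E'(b)=0$, $E''(b)\ge0$, and $e_j(s)=O\{(s-b)^2\}$. So $\log P_j$ has derivative $\omega_j=1/(\varphi_j-b)$ at $b$. It follows that $\log G_j$ has derivative $H-\omega_j\ge0$, where $H=\sum_S\omega_j/\nu=-\chi'(b)/\chi(b)$. Therefore $\sum_S\omega_j^2\le\nu H^2$, and
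$$
E''(b)=\nu(\chi''/\chi-H^2)+\sum_S\omega_j^2<0,
$$
a contradiction. The Lipschitz property follows from $\log G_k=\sum_j\log P_j/(m-1)-\log P_k$.

(c) If $P_k'(b)=0$, convexity gives $P_k(b)=1$, so $k$ never bids above $b$. Otherwise the tangent inequality for $1/P_k$ at $b$ is the stated optimality. By single crossing, a type above $\xi_k$ strictly prefers a bid just above $b$ to every bid in $[b_0,b]$. A type below $\xi_k$ strictly prefers a bid just below $b$ to every bid above $b$. ∎

Call $(F_k)$ *regular* if each $F_k$ is continuous with support $[0,\sigma_k]$, and its elasticity $vF_k'(v)/F_k(v)$ is Lipschitz, bounded away from zero, and tends to some $a_k\ge1$ at zero. Then $F_k(v)$ is a constant times $v^{a_k}\{1+O(v)\}$. Also, $x_k'$ is Lipschitz, lies in $[c,C]$, and tends to $1/a_k$ at $-\infty$. By assumption 1, the observed and counterfactual games are both regular.

For any equilibrium, write $y_k=\log G_k(e^t)$, $h=y'$, and $w=Ah$. Lemma 1 gives $w_k=b/(\xi_k-b)$ almost everywhere. Tildes refer to a second game, and $\Delta=\tilde y-y$.

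**Lemma 2.** *Let $(F_k)$ be regular and suppose that*
$$
|\tilde F_k(v)/F_k(v)-1|\le K\rho(v)\qquad\text{for all }v\ge K\varepsilon^2. \tag{8}
$$
*There are $C,\kappa>0$, depending also on $K$, such that for any equilibria of the two games and almost all $b\ge C\varepsilon^2$:*

*(a) $\tilde G_k(b)\asymp(b\wedge1)^{a_k}$, $\tilde\xi_k\wedge\sigma_k\le Cb$, and $\tilde w_k\le C$. The same holds without tildes for almost all $b>0$.*

*(b) $|\Delta|\le C\rho(b)^\kappa$.*

**Proof.** (a) We drop the tildes. For $v\ge C\varepsilon^2$, (8) gives $F_k(v)\asymp(v\wedge1)^{a_k}$. Since $G_k\ge F_k$, we obtain the lower bound on $G_k$ and $b_0\le C\varepsilon^2$.

Suppose that $G_k(b)\ge Mb^{a_k}$ for a large $M$. By lemma 1(c), $v:=\xi_k\wedge1\ge cM^{1/a_k}b$. Comparing the bids $b$ and $v/2$ gives $P_k(b)\ge P_k(v/2)/2$. So $G_j(b)\ge G_j(v/2)/2\ge cv^{a_j}$ for $j\ne k$. Also $G_k(b)\ge F_k(\xi_k-)\ge cv^{a_k}$.

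Choose $v'=c'v$, with $c'$ independent of $M$, such that $F_j(v')<G_j(b)/2$ for all $j$. For large $M$ we have $v'\ge4b$. Now move $s$ down from $b$. As long as $G_j(s)\ge G_j(b)/2$ for all $j$, lemma 1(c) gives $\xi_j(s)>v'$. Integrating $(\log P_j)'\le1/(v'-s)$ then gives $P_j(s)\ge\frac34P_j(b)$ for all $j$, and so $G_j(s)\ge\frac34G_j(b)$ for all $j$.

By continuity, this persists down to $b_0$. Then $G_j(b_0)>F_j(v')\ge F_j(b_0)$ for all $j$, contrary to lemma 1(a). This proves the upper bound on $G_k$, and the bound on $\xi_k$ follows from lemma 1(c).

Finally, if $\xi_k<\infty$, then $(\xi_k-b)P_k(b)\ge(b/2)P_k(b/2)\ge cbP_k(b)$. So $w_k\le C$. For the regular game, let $\varepsilon\downarrow0$.

(b) Let $t_*=\log(C\varepsilon^2)$. By (a), $\Delta$ is bounded and Lipschitz on $[t_*,\infty)$. Put $d_k=\log F_k(\tilde\xi_k)-\log F_k(\xi_k)$. Lemma 1(c) and (8) give $\Delta_k=d_k+O\{\rho(b)\}$.

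If $d_k\ne0$, let $\xi'<\xi''$ be the two numbers $\xi_k\wedge\sigma_k$ and $\tilde\xi_k\wedge\sigma_k$. Both lie in $(b,Cb]$. Then $|d_k|\le C(\xi''-\xi')/b$, while $\tilde w_k-w_k$ has the opposite sign to $d_k$ and absolute value at least $c(\xi''-\xi')/b$. Hence $d_k(\tilde w_k-w_k)\le-cd_k^2$. Since $A\Delta'=\tilde w-w$,
$$
(\Delta^\top A\Delta)'=2\Delta^\top(\tilde w-w)\le-c|\Delta|^2+C\rho(e^t). \tag{9}
$$
Fix $s\ge t_*$, multiply (9) by $e^{-\kappa|t-s|}$, and integrate by parts over $[t_*,\infty)$. For small $\kappa<1/3$, the term from differentiating the weight is absorbed by $c|\Delta|^2$. We obtain
$$
\int_{t_*}^\infty e^{-\kappa|t-s|}|\Delta|^2dt\le Ce^{-\kappa(s-t_*)}+C\int_{t_*}^\infty e^{-\kappa|t-s|}\rho(e^t)\,dt\le C\rho(e^s)^{3\kappa}.
$$
Because $\Delta$ is bounded and Lipschitz, $|\Delta(s)|^3\le C\int_s^{s+1}|\Delta|^2dt$. ∎

**Lemma 3.** *Let $(F_k)$ be regular. Assumption 2 holds if the $\sigma_k$ are equal or $m=2$. Under assumption 2, on $(-\infty,\bar t]$ we have $\xi_k=V_k(G_k)$, $c\le h_k\le C$ and $|h'|\le C$. Moreover, $h'$ is locally Lipschitz and $h_k\to a_k$ as $t\to-\infty$.*

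**Proof.** Let $\bar t$ be the logarithm of the highest bid and $H=\sum_jh_j$, so that $w_k=H-h_k$. Suppose that $G_k$ reaches one before $\bar t$. If $m=2$, the rival would not bid above that point, a contradiction. If the $\sigma_j$ are equal, then above that point $h_k=0$, so $w_k\ge w_j$ and $\xi_j\ge\xi_k\ge\sigma_k$ for all $j$. Then every $G_j$ equals one there, again a contradiction.

Given a common endpoint, lemma 1(c) gives $\xi_k=V_k(G_k)$. Hence
$$
(Ay')_k=W\{x_k(y_k)-t\},\qquad W(u)=1/(e^u-1), \tag{10}
$$
with $c\le w_k\le C$ by lemma 2. This gives the stated smoothness, as well as $w_k'=w_k(1+w_k)(1-x_k'h_k)$. At $\bar t$, we have $h_k=w_k/(m-1)>0$ if the $\sigma_j$ are equal. If $m=2$, then $h_1=w_2>0$ and $h_2=w_1>0$. This proves the first claim.

If $h_k=0$ at an interior point, then $h_k'=0$ there, since $h_k\ge0$. But then $w_k=H$ and $\sum_{j\ne k}w_j=(m-2)H$, so
$$
(m-1)h_k'=\sum_{j\ne k}w_j'-(m-2)w_k'\le\sum_{j\ne k}w_j(1+w_j)-(m-2)H(1+H)=-\sum_{j\ne k}w_jh_j<0.
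$$
Thus $h_k>0$ everywhere.

For the limit, put $w_k^0=\sum_{j\ne k}a_j$ and $\xi_k^0=b(1+1/w_k^0)$. Let $y_k^0$ be the logarithm of the leading power term of $F_k$, evaluated at $\xi_k^0$. Then $Ay^{0\prime}=w^0$. The difference $u=y-y^0$ is bounded and Lipschitz, and $u_k=a_k\log(\xi_k/\xi_k^0)+O(e^t)$. As in (9), $(u^\top Au)'\le-c|u|^2+Ce^t$. So $u$ is square integrable and tends to zero at $-\infty$. Therefore $w\to w^0$ and $h_k\to a_k$, which also gives $h_k\ge c$. ∎

Apply lemma 3 to the observed game, where $a_i=\sigma_i=1$ and $\gamma_i=bh_i/w_i^2$ at $b=\beta_i(v)$. This gives
$$
g_i\asymp\beta_i'\asymp1,\quad |g_i'(b)|\le C/b,\quad \beta_i(v)\asymp v-\beta_i(v)\asymp\gamma_i(v)\asymp v,\quad|\gamma_i'|\le C. \tag{11}
$$

**Remark 1.** Suppose that the common lower endpoint $\underline v$ is positive and all $\sigma_k=1$. Steps 1 and 2 are translation equivariant, so subtract $\underline v$. Negative bids are now allowed, but $b_0\ge0$ still holds. Otherwise, lemma 1(a) gives some $j$ with $G_j(b_0)=0$. Any other bidder $k$ has $U_k(v)\ge U_k(0)>0$, while $P_k(b)\to0$ as $b\downarrow b_0$. Her bids stay above and away from $b_0$, contrary to its definition. All results then hold after bids below $b_0$, which never win, are raised to $b_0$.

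### A.2 The derivative

Here $y,h,w,\xi$ refer to the counterfactual game. Extend $x_k$ linearly beyond zero, and continue the solution of (10) to $\bar t+d$, where $d>0$ is small enough that $h_k\ge c$. This extends $w,\xi,D,\mu$ and $\Lambda$. Take $J_k^\circ$ to be constant beyond $\sigma_k$. By lemma 3, $\mu_k\asymp1/(be^{y_k})$, and $\mu_k'/\mu_k$ and $\Lambda$ are bounded.

Let $X$ be the fundamental matrix of $z'=-A^{-1}Dz$, with $X(\bar t)=I$.

**Lemma 4.** *There are a projection $\Pi$ onto $\operatorname{span}h(\bar t)$ and a number $\lambda_1>1$ such that, for $s,t\le\bar t+d$,*
$$
|X(t)\Pi X(s)^{-1}|\le Ce^{-\lambda_1(t-s)}\ \ (s\le t),\qquad|X(t)(I-\Pi)X(s)^{-1}|\le C\ \ (s\ge t). \tag{12}
$$
*Problem (3) has a unique solution. It satisfies $|\Delta^\circ(t)|\le C\|\delta\|_\infty e^{-t}$, so $L$ is bounded. Under (5),*
$$
|N^\circ(t)|+|z^\circ(t)|\le C(\varepsilon e^{-t/2}+\varepsilon^2e^{-t}). \tag{13}
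$$

**Proof.** By lemma 3, $D\to D^0$ as $t\to-\infty$, where $D^0_k=w_k^0(1+w_k^0)/a_k$. The matrix $A$ has one positive and $m-1$ negative eigenvalues. So $-A^{-1}D^0$ is diagonalizable, with one negative eigenvalue $-\lambda$ and $m-1$ positive ones. Further,
$$
\sum_k\frac1{1+D_k^0}=\sum_k\frac{a_k}{\sum_ja_j+(w_k^0)^2}<1.
$$
Hence $D^0-A=D^0+I-\mathbf 1\mathbf 1^\top$ is positive definite. If $D^0u=\lambda Au$ with $u\ne0$, then $0<u^\top Au<u^\top D^0u=\lambda u^\top Au$. Thus $\lambda>1$.

We use two standard facts about exponential dichotomies on a half-line (Coppel, 1978, lectures 2 and 4). A dichotomy survives perturbations that vanish at infinity, with the same dimensions and an arbitrarily small loss in the exponent. Also, any complement of the decaying subspace may be used to define the projection. Apply these facts after shifting the spectrum so that the gap between $-\lambda$ and the positive eigenvalues is centered at zero. The solutions that decay at $-\infty$ then form an $(m-1)$-dimensional space. The bounds (12) hold for any $\lambda_1\in(1,\lambda)$ and any projection along this space.

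It remains to check that $h(\bar t)$ spans a complement. A nonzero decaying solution has $(z^\top Az)'=-2z^\top Dz<0$, so $z(\bar t)^\top Az(\bar t)<0$. In contrast, $h^\top Ah=\sum_{j\ne k}h_jh_k>0$.

By (2) and (11), $|J_k^\circ(v)|\le CF_k^*(v)\|\delta\|_\infty$. Under (5), $|\delta_i(b)|\le\varepsilon\sqrt b+\varepsilon^2$, and so
$$
|J_k^\circ(v)|\le CF_k^*(v)(\varepsilon\sqrt v+\varepsilon^2). \tag{14}
$$
These give $|N^\circ|\le C\|\delta\|_\infty e^{-t}$ and the bound on $N^\circ$ in (13). Let $\Gamma(t,s)$ equal $X(t)\Pi X(s)^{-1}$ for $s\le t$, and $-X(t)(I-\Pi)X(s)^{-1}$ for $s>t$. For $t\le\bar t$, the function
$$
z^\circ(t)=\int_{-\infty}^{\bar t}\Gamma(t,s)\Lambda(s)N^\circ(s)\,ds+X(t)(I-\Pi)A^{-1}N^\circ(\bar t)
$$
solves (4) and gives $\Delta^\circ(\bar t)\in\operatorname{span}h(\bar t)$. We continue it to $\bar t+d$ by (4). The bounds on $z^\circ$ follow from (12), which implies
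$$
\int_{-\infty}^{\bar t+d}|\Gamma(t,s)|e^{-\omega s}ds\le Ce^{-\omega t}\qquad\text{for }\omega\in\{\tfrac12,\tfrac23,1\}. \tag{15}
$$
A nonzero homogeneous solution with $z(\bar t)\in\operatorname{span}h(\bar t)$ grows at least like $e^{-\lambda_1t}$ at $-\infty$. This proves uniqueness. ∎

### A.3 Pseudo values

Let $J_k(v)=\int_0^v(\tilde F_k^*-F_k^*)$ and $I_k(q)=\int_0^q(\tilde V_k^*-V_k^*)$, where $\tilde V_k^*$ is the quantile function of $\tilde F_k^*$.

**Lemma 5.** *Under (5), there is a constant $K$ such that:*

*(a) $\tilde F_k^*$ and $F_k^*$ satisfy (8).*

*(b) $1-\tilde F_k^*(\sigma_k+u)\le K\varepsilon^2/u^2$ for $0<u\le1$, and $\int_{\sigma_k}^\infty(1-\tilde F_k^*)\le K\varepsilon^{4/3}$.*

*(c) For $v\in[K\varepsilon^2,\sigma_k]$ and $q=F_k^*(v)$, both $J_k(v)$ and $-I_k(q)$ equal $J_k^\circ(v)+O\{vq\rho(v)^2\}$.*

**Proof.** Fix an observed bidder $i$ and let $v\ge K\varepsilon^2$, with $K$ large.

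*Step 1: a best response.* Let $p(v)$ be the largest maximizer of $pv-p\tilde P_i^{-1}(p)$. Then $\tilde\alpha_i(p)\le v$ if and only if $p\le p(v)$. The bid $\tilde b=\tilde P_i^{-1}\{p(v)\}$ maximizes $(v-s)\tilde P_i(s)$, and $\tilde P_i(\tilde b)=p(v)$. Denote the maximum by $\tilde U_i(v)$.

By (5) and (11), every subinterval of $[0,\bar b]$ of length $C\varepsilon^2$ has positive mass of order $\varepsilon^2$ under each $\tilde G_j$. Hence
$$
\tilde F_i(v)=\tilde G_i(\tilde b)+O(\varepsilon^2). \tag{16}
$$

*Step 2: its error.* Let $v\le1$, $b=\beta_i(v)$ and $\rho=\rho(v)$, so that $\varepsilon/\sqrt v=\rho^{3/2}$. For a small constant $c_1$, we have $v\tilde P_i(c_1v)<(v-b)\tilde P_i(b)$ once $K$ is large. So $\tilde b\ge c_1v$.

Put $u=|\tilde b-b|/v$ and $R=\log(\tilde P_i/P_i)$. By (5), $Z_j=O(\rho^{3/2})$ on $[c_1v,v\wedge\bar b]$, and
$$
|R(\tilde b)-R(b)|\le C(\rho^{3/2}\sqrt u+\rho^3).
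$$
The true log payoff $\log\{(v-s)P_i(s)\}$ has derivative
$$
\frac{v-\beta_i^{-1}(s)}{\{\beta_i^{-1}(s)-s\}(v-s)}. \tag{17}
$$
By (11), it is therefore at least $cu^2$ lower at $\tilde b$ than at $b$. Optimality of $\tilde b$ gives $cu^2\le R(\tilde b)-R(b)$, and so $u\le C\rho$.

Let $\Psi_i=\log(\tilde U_i/U_i)$. It lies between $R(b)$ and $R(\tilde b)$, so
$$
\Psi_i(v)=Y_i(v)+O(\rho^2). \tag{18}
$$
The function $\tilde U_i$ is convex, with derivative $\tilde P_i(\tilde b)$ almost everywhere. Hence
$$
\Psi_i'(v)=\frac1{v-\tilde b}-\frac1{v-b}=\frac{\tilde b-b}{(v-b)^2}+O(\rho^2/v).
$$
Also, (5), (11) and (16) give $\tilde F_i(v)-F_i(v)=\delta_i(b)+g_i(b)(\tilde b-b)+O(v\rho^2)$. This is $O(v\rho)$, which proves (a) for $v\le\sigma_k$. Monotonicity extends (a) to larger $v$. Combining the last two expansions gives, almost everywhere,
$$
\tilde F_i/F_i-1=Z_i\circ\beta_i+\gamma_i\Psi_i'+O(\rho^2). \tag{19}
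$$

*Step 3: the upper tail.* Let $v=1+u$ with $0<u\le1$. Then $\tilde b\ge c_1$, and (17) is at least $cu$ on $[c_1,\bar b]$. Comparing $\tilde b$ with $\bar b$ gives
$$
cu(\bar b-\tilde b)\le C\{\varepsilon(\bar b-\tilde b)^{1/2}+\varepsilon^2\}.
$$
So $\bar b-\tilde b\le C\varepsilon^2/u^2$, and (5) and (16) give the first claim in (b). By (a) and the bound on $\tilde\alpha_i(1)$, the integral in (b) is at most
$$
C\int_0^1\min(\varepsilon^{2/3},\varepsilon^2/u^2)\,du+C\varepsilon^2\varepsilon^{-2/3}=O(\varepsilon^{4/3}).
$$

*Step 4: integration.* Let $\tilde\Phi_k=\prod_i\tilde F_i^{a_{ki}}$. By (19),
$$
\tilde\Phi_k-\Phi_k=\Phi_k\sum_ia_{ki}(Z_i\circ\beta_i+\gamma_i\Psi_i')+O(\Phi_k\rho^2).
$$
Integrate from $K\varepsilon^2$ to $v$, integrate the term in $\Psi_i'$ by parts, and use (18). Since $|(\Phi_k\gamma_i)'|\le C\Phi_k$, the result agrees with (2) up to $O\{v\Phi_k(v)\rho(v)^2\}$. The contributions from $[0,K\varepsilon^2]$ are $O(\varepsilon^{2+2a_k})$, by monotonicity and (14), and so are within this error. This proves (c) for $J_k$.

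For $I_k$, we have the identity
$$
I_k(q)+J_k(v)=\int_v^{\tilde V_k^*(q)}\{q-\tilde F_k^*(u)\}\,du.
$$
The integrand is at most $|q-\tilde F_k^*(v)|\le Cq\rho$ in absolute value. By (a), the part of the range inside $[0,\sigma_k]$ has length $O(v\rho)$. The range extends beyond $\sigma_k$ only if $q\ge1-C\varepsilon^{2/3}$, and that part contributes $O(\varepsilon^{4/3})$ by (b). ∎

### A.4 The counterfactual equilibrium

We omit stars and assume (5). By lemma 5(a), lemma 2 applies to the true and estimated counterfactual games. Lemmas 1(c) and 5(b) show that
$$
\tilde\xi_k\le\sigma_k+C\varepsilon/(1-\tilde G_k)^{1/2}\qquad\text{whenever }\tilde G_k\le1-K_1\varepsilon^2, \tag{20}
$$
for any large constant $K_1$. Let $t_1$ be the largest $t$ at which $\tilde G_k(e^t)\le1-K_1\varepsilon^2$ for all $k$. The next lemma shows that the inconsistent top pseudo values do no harm.

**Lemma 6.** *For every large fixed $K_1$, we have $t_1\to\bar t$ as $\varepsilon\to0$, and $\tilde y(t_1)=O(\varepsilon^2)$.*

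**Proof.** By lemma 2(b), $t_1\ge\bar t-o(1)$ and $\tilde y=o(1)$ on $[t_1\wedge\bar t,\infty)$. There $\tilde\xi_k\ge\sigma_k-o(1)$ for all $k$.

Let $S(t)=\{k:\tilde G_k(e^t)\le1-K_1\varepsilon^2\}$. Given $\eta>0$, take $d'>0$ small and $K_1$ large. On $[t_1\wedge\bar t,\bar t+d']$ we then have $\tilde w_k\le w_k(\bar t)+\eta$ for all $k$. By (20), we also have $\tilde w_k\ge w_k(\bar t)-\eta$ for $k\in S(t)$.

Before $t_1$, every bidder is in $S(t)$. So on this interval and for small $\eta$, all components of $\tilde h=A^{-1}\tilde w$ are at least $c$ until $t_1$. Since $\tilde y(\bar t)=o(1)$, this gives $t_1\le\bar t+o(1)$.

After $t_1$, some bidder is outside $S(t)$. As long as $S(t)$ is not empty,
$$
\sum_{k\notin S}\tilde h_k=\sum_{k\in S}\tilde w_k-\frac{|S|-1}{m-1}\sum_k\tilde w_k\ \ge\ \sum_{k\notin S}h_k(\bar t)-2m\eta\ \ge\ c.
$$
Once $k$ has left $S(t)$, $\tilde y_k$ can rise by only $O(\varepsilon^2)$. So $S(t)$ is empty by time $t_1+C\varepsilon^2$. Since $\tilde h$ is bounded, $\tilde y(t_1)=O(\varepsilon^2)$. ∎

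**Proof of theorem 1.** Let $t_0=\log(K_0\varepsilon^2)$ and write $\rho=\rho(e^t)$. We work on $[t_0,t_1]$, with $y$ extended as in A.2. Define $r_k$ by $\tilde\xi_k=V_k(\tilde G_k)(1+r_k)$. Lemma 1(c), (8) and (20) give
$$
|r_k|\le C\rho+C\varepsilon/(1-\tilde G_k)^{1/2}. \tag{21}
$$
By this and lemmas 2 and 6, both $r$ and $\Delta$ are uniformly as small as we like if $K_0,K_1$ are large and $\varepsilon$ is small.

*Step 1: the differential equation.* We have $\tilde w_k=W\{x_k(\tilde y_k)+\log(1+r_k)-t\}$ and $W'=-W(1+W)$. A Taylor expansion around (10) gives
$$
(A\Delta')_k=-D_k\Delta_k-w_k(1+w_k)r_k+O(|\Delta|^2+|r|^2). \tag{22}
$$
In particular, $\tilde h=h+O(|\Delta|+|r|)$, so $\tilde h_k\ge c$. Thus $\tilde G_k$ is strictly increasing, and $\tilde\xi_k=\tilde V_k(\tilde G_k)$ almost everywhere by lemma 1(c). Consequently,
$$
\frac d{dt}I_k(\tilde G_k)=V_k(\tilde G_k)\,r_k\,\tilde G_k\tilde h_k=\xi_ke^{y_k}h_kr_k\{1+O(|\Delta|+|r|)\}.
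$$
Put $N_k=\mu_kI_k(\tilde G_k)$ and $z=\Delta+A^{-1}N$. Then $w_k(1+w_k)r_k=N_k'-(\mu_k'/\mu_k)N_k+O(|\Delta|^2+|r|^2)$, and (22) becomes
$$
z'+A^{-1}Dz=\Lambda N+O(|\Delta|^2+|r|^2).
$$

Now $V_k(\tilde G_k)-\xi_k\wedge\sigma_k=O(b|\Delta|)$ and $|J_k'|\le CF_k\rho$. So lemma 5(c) gives
$$
N=N^\circ+O(\rho^2+|\Delta|^2). \tag{23}
$$
By (13), $N^\circ$, $z^\circ$ and $\Delta^\circ$ are $O(\rho^{3/2})$ on $[t_0-1,\bar t+d]$. Lemma 5(c), the bound on $J_k'$, and (4) also give, for $s,t$ in this interval with $|s-t|\le1$,
$$
|\Delta^\circ(s)-\Delta^\circ(t)|\le C(\rho^2+\rho|s-t|). \tag{24}
$$

By (4) and (23), the error $\zeta=z-z^\circ$ satisfies $\zeta'+A^{-1}D\zeta=f$, where $f=O(\rho^2+|\Delta|^2+|r|^2)$. Variation of constants gives
$$
\zeta(t)=X(t)\Pi X(t_0)^{-1}\zeta(t_0)+X(t)(I-\Pi)X(t_1)^{-1}\zeta(t_1)+\int_{t_0}^{t_1}\Gamma(t,s)f(s)\,ds. \tag{25}
$$

*Step 2: the three terms in (25).* Since $\zeta(t_0)$ is bounded, (12) bounds the first term by $Ce^{-(t-t_0)}\le CK_0\rho^2$.

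For the second term, lemma 6 and $y(\bar t)=0$ give
$$
\Delta(t_1)=-(t_1-\bar t)h(\bar t)+O\{\varepsilon^2+(t_1-\bar t)^2\},\qquad|t_1-\bar t|\le C\{|\Delta(t_1)|+\varepsilon^2\}.
$$
Also $\Delta^\circ(\bar t)\in\operatorname{span}h(\bar t)$. By (23) and (24), $\zeta(t_1)$ is therefore within $O\{\varepsilon^{4/3}+|\Delta(t_1)|^2\}$ of $\operatorname{span}h(\bar t)$. Since $X(t_1)^{-1}=I+O(|t_1-\bar t|)$, the second term is $O\{\varepsilon^{4/3}+|\Delta(t_1)|^2\}$.

For the third term, (21) gives $r_k^2\le C\rho^2+C\varepsilon^2/(1-\tilde G_k)$. The last summand is $O(\rho^2)$ where $\tilde G_k\le1/2$. Over the rest of $[t_0,t_1]$ it integrates to $O\{\varepsilon^2\log(1/\varepsilon)\}$, because $\tilde h_k\ge c$. By (12) and (15), the parts of $f$ other than $|\Delta|^2$ thus contribute $O(\rho^2)$.

*Step 3: absorbing the quadratic term.* Define
$$
\theta=\sup_{[t_0,t_1]}|\Delta-\Delta^\circ|/\rho^2<\infty,\qquad\eta=\sup_{[t_0,t_1]}|\Delta-\Delta^\circ|.
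$$
Then $|\Delta|^2\le2|\Delta^\circ|^2+2|\Delta-\Delta^\circ|^2\le(C+2\eta\theta)\rho^2$. Steps 1 and 2 and (15) give $\theta\le CK_0+C\eta\theta$, with $C$ independent of $K_0$. By lemma 2(b) and (13), we can fix $K_0$ so large that $C\eta\le1/2$ for all small $\varepsilon$. Hence
$$
\Delta=\Delta^\circ+O(\rho^2)\qquad\text{on }[t_0,t_1]. \tag{26}
$$

*Step 4: quantiles.* Suppose first that $\tilde G_k(e^{t_0})<\tau\le\tilde G_k(e^{t_1})$. Put $s=\log\tilde Q_k(\tau)$ and $t=\log Q_k(\tau)$. Then $y_k(s)-y_k(t)=-\Delta_k(s)$. By (24) and (26),
$$
s-t=-\Delta_k^\circ(t)/h_k(t)+O(\rho^2). \tag{27}
$$
Exponentiating proves the claim for these $\tau$, since $e^t\rho^2\le C\varepsilon^{4/3}$.

For smaller $\tau$, all of $\tilde Q_k(\tau)$, $Q_k(\tau)$ and $L_k\delta(\tau)$ are $O(\varepsilon^2)$, by lemma 2(a) and (13).

Larger $\tau$ lie within $O(\varepsilon^2)$ of one, by lemma 6. Over this range $Q_k$ varies by $O(\varepsilon^2)$, and $L_k\delta$ varies by $O(\varepsilon^{4/3})$ by (24). A type $v\le C\varepsilon^{-2/3}$ who bids $b>e^{t_1}$ must have $v-b\ge(v-e^{t_1})\tilde P_k(e^{t_1})$. Hence $b-e^{t_1}\le Cv\varepsilon^2\le C\varepsilon^{4/3}$, so $\tilde Q_k$ also varies by $O(\varepsilon^{4/3})$. ∎

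### A.5 Inference

**Proof of theorem 2.** (i) Take $\varepsilon=C\sqrt{\log T/T}$. Apply Bernstein's inequality to the $O(T^2)$ intervals with endpoints on a grid of mesh $1/T$, and use monotonicity between grid points. Since the $g_i$ are bounded, the first condition in (5) holds with probability tending to one.

For the second condition, let $b_p=\tilde P_i^{-1}(p)$. Then
$$
\tilde\alpha_i(1)=\sup_{p<1}\frac{b_1-pb_p}{1-p}\le\bar b+\sup_{p<1}\frac{b_1-b_p}{1-p}.
$$
If $b_p<b_1$, then $1-p\ge1/T$. The first condition also gives $1-p\ge c(\bar b-b_p)-C\varepsilon^2$. Hence $\tilde\alpha_i(1)\le C(1+T\varepsilon^2)=O(\log T)$, which is eventually below $\varepsilon^{-2/3}$.

Theorem 1 now gives the expansion. Weak convergence follows from Donsker's theorem and the boundedness of $L$.

(ii) Let $\psi_i$ be smooth with compact support in $(0,\bar b)$ and $\int\psi_i\,dG_i=0$. Let $G_{i,s}$ have density $g_i(1+s\psi_i)$. Near both endpoints, $G_{i,s}=G_i$.

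By lemma 3, for small $|s|$ the inverse bid functions $b+P_{i,s}/P_{i,s}'$ have positive, locally Lipschitz derivatives. They therefore define value distributions $F_{i,s}$ that satisfy assumption 1, and by single crossing $G_s$ is their equilibrium. This is a submodel with score $\sum_i\psi_i(b_i)$. These scores form a linear space that is dense among additive, mean-zero, square-integrable functions of the bids.

Steps 1 and 2 of the estimator, applied to $G_s$, return $F_s$, and (5) holds with $\varepsilon=C|s|$. By theorem 1, the counterfactual quantiles along this path equal $Q^*+L(G_s-G)+O(|s|^{4/3})$. Define
$$
\phi_{k\tau}(b_1,\dots,b_n)=L_k\big[\{\mathbb 1(b_i\le\cdot)-G_i\}_{i=1}^n\big](\tau).
$$
The operator $L$ consists of integrals and point evaluations. By Fubini's theorem, the pathwise derivative of $Q_k^*(\tau)$ is therefore $\mathbb E\{\phi_{k\tau}\sum_i\psi_i(b_i)\}$.

The function $\phi_{k\tau}$ is bounded, additive and has mean zero, so it is the efficient influence function. By (i), it is also the influence function of $\hat Q_k^*(\tau)$. An estimator that is asymptotically linear with the efficient influence function is regular and efficient (van der Vaart, 1998, lemma 25.23).

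(iii) Let $G_T^\dagger$ be the vector of bootstrap empirical distributions. Given the data, apply Bernstein's inequality to the $O(T^2)$ intervals determined by the sample. Together with the bound in (i), this shows that $G_T^\dagger$ satisfies the first condition in (5), with a larger $C$ and with probability tending to one. The second condition follows as in (i). Applying theorem 1 twice gives
$$
\sqrt T(\hat Q^{*\dagger}-\hat Q^*)=L\{\sqrt T(G_T^\dagger-G_T)\}+o_p(1).
$$
The claim follows from the bootstrap version of Donsker's theorem (van der Vaart, 1998, theorem 23.7). ∎

### A.6 Derived objects

**Proof of theorem 3.** We omit stars. It suffices to show that, under (5), the error in each object is a bounded linear functional of $\delta$ plus $O(\varepsilon^{4/3})$. The functionals below again consist of integrals and point evaluations, so the proof of theorem 2 then applies unchanged.

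In the notation of (27), $\log\tilde p_k(\tau)=(Ay)_k(s)+(A\Delta)_k(s)$ and $\log p_k(\tau)=(Ay)_k(t)$. Also $p_k\le Ce^t$. So (24), (26) and (27) give
$$
\tilde p_k=p_k+p_k\{(A\Delta^\circ)_k-w_k\Delta_k^\circ/h_k\}(t)+O(\varepsilon^{4/3}).
$$
This extends to all $\tau$ as in step 4 of the proof of theorem 1. By lemma 4, the linear term is at most $C\|\delta\|_\infty=O(\varepsilon)$. Together with theorem 1, this handles the first two integrals in (6).

For the third integral, lemma 5 gives $\int|\tilde V_k-V_k|\,d\tau=\int|\tilde F_k-F_k|\,dv=O(\varepsilon^{2/3})$. So the cross term $\int(\tilde V_k-V_k)(\tilde p_k-p_k)\,d\tau$ is $O(\varepsilon^{5/3})$. Lemma 5 and (14) also give $I_k=-J_k^\circ\circ V_k+O(\varepsilon^{4/3})$ uniformly on $(0,1]$. Integration by parts yields
$$
\int_0^1(\tilde V_k-V_k)p_k\,d\tau=-J_k^\circ(\sigma_k)+\int_0^1(J_k^\circ\circ V_k)\,dp_k+O(\varepsilon^{4/3}).
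$$

Finally, the expected second price is $\int_0^\infty\pi\{F_1(v),\dots,F_m(v)\}\,dv$, where $\pi$ is a polynomial that vanishes at $(1,\dots,1)$. By lemma 5(b), the range $v>1$ contributes $O(\varepsilon^{4/3})$. On $[0,1]$, lemma 5(a) gives $\tilde F_k-F_k=O(\varepsilon^{2/3})$. So the error is
$$
\sum_k\int_0^1\partial_k\pi(F)\,dJ_k+O(\varepsilon^{4/3}).
$$
Integrate by parts and use $J_k=J_k^\circ+O(\varepsilon^{4/3})$, which holds uniformly on $(0,1]$ by lemma 5 and (14). ∎
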